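\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\LL}{\mathcal{L}_0}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\spn}{span}

\begin{document}
\title[The {\L}ojasiewicz exponent]{The {\L}ojasiewicz exponent in non-degenerate deformations of hypersurface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the {\L}ojasiewicz exponent is constant in all non-degenerate $\mu$-constant deformations of isolated hypersurface singularities in $\CC^n$ if and only if $n\le5$. This extends a theorem of Brzostowski, Krasi\'nski and Oleksik from three to four and five variables, and disproves their prediction in every higher dimension.
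\end{abstract}
\maketitle

\section{Introduction}

Consider a holomorphic germ $f:(\CC^n,0)\to(\CC,0)$ with an isolated critical point, and write $\mu(f)$ for its Milnor number. The \emph{{\L}ojasiewicz exponent} $\LL(f)$ is the least $\alpha$ for which an inequality $|\nabla f(z)|\ge c|z|^\alpha$, $c>0$, holds near $0$. Equivalently,
\begin{equation}\label{arcs}
\LL(f)=\max_\gamma\frac{\ord(\nabla f\circ\gamma)}{\ord\gamma},
\end{equation}
where $\gamma$ runs over the non-zero holomorphic arcs through the origin.

B.~Teissier \cite{Tei} showed that $\LL$ is lower semicontinuous in $\mu$-constant families and asked whether it is constant in them. The answer is positive for plane curves, for Whitney equisingular families \cite{Tei} and for semiquasihomogeneous singularities \cite{Brz}. S.~Brzostowski, T.~Krasi\'nski and G.~Oleksik \cite{BKO} proved that it is positive for $n=3$ when all members of the family are non-degenerate in the sense of Kushnirenko. They predicted that the same holds for every $n$.

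We determine the exact range of their theorem. It is true for $n\le5$ and false for all $n\ge6$. In six variables, the family
\begin{equation}\label{family}
f_t=u(z^2-y^3)+v(xz-ty^2)+u^4+v^2+w^2y^2+w^4+wx^k+y^{k-2},\quad k\ge7,
\end{equation}
is non-degenerate and $\mu$-constant for $|t|\le1/2$, whereas
\[
\LL(f_0)=\tfrac43k-1<2k-5=\LL(f_t)\qquad(t\ne0).
\]

The proof for $n\le 5$ begins with a description of $\LL$ by Newton numbers (Theorem~\ref{formula}). B.~Sigur{\dh}sson \cite{Sig} has given a closely related formula in all dimensions, and we prove the variant we need directly. We then show that a jump of $\LL$ forces a special flip of triangulations of the Newton polyhedron, and that no such flip exists in five or fewer variables.

Several tools are borrowed. Writing Newton numbers as non-negative sums rests on the theory of local $h$-polynomials \cite{Sta,KS,dCMM}, which F.~Selyanin \cite{Sel} applied to Arnold's monotonicity problem. The idea of deducing a pyramid structure from the vanishing of a local $h$-polynomial by toric intersection theory is due to M.~Larson, S.~Payne and A.~Stapledon \cite{LPS}. The family \eqref{family} is a perturbation, in the manner of L\^e and Iomdin, of a quasihomogeneous polynomial with one-dimensional critical locus.

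\section{The Newton polyhedron of a singularity}

Put $[n]=\{1,\dots,n\}$, and let $e_1,\dots,e_n$ be the standard basis of $\RR^n$. The polyhedron \emph{generated} by $X\subset\RR^n_+$ is $\operatorname{conv}X+\RR^n_+$. The \emph{Newton polyhedron} $\Gamma_+(f)$ is generated by the exponents of the monomials of $f$. The germ $f$ is \emph{non-degenerate} if, for each compact face of $\Gamma_+(f)$, the sum of the terms of $f$ on that face has no critical point in $(\CC^*)^n$.

A polyhedron $\Gamma$ is \emph{convenient} if it meets every axis. Its \emph{Newton number} is then
\[
\nu(\Gamma)=\sum_{S\subset[n]}(-1)^{n-|S|}\,|S|!\,\operatorname{vol}_{|S|}(\RR_+^S\setminus\Gamma),
\]
where the empty set contributes $(-1)^n$. Kushnirenko \cite{Kou} proved that $\mu(f)=\nu(\Gamma_+(f))$ for convenient non-degenerate $f$. We shall compute Newton numbers with triangulations.

\subsection*{Triangulations}
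A \emph{triangulation} $T$ is a simplicial fan with support $\RR^n_+$, together with a non-zero lattice vector, not necessarily primitive, on each ray. These vectors are the \emph{vertices}. A \emph{face} is a set $E$ of vertices, possibly empty, that spans a cone of the fan. Its support $\supp E$ is the set of $j$ such that $v_j>0$ for some $v\in E$.

A face $E$ is \emph{interior} if $\supp E=[n]$, \emph{full} if $|E|=|\supp E|$, and a \emph{facet} if $|E|=n$. For a full face $\tau$, let $\det\tau$ be the absolute value of its determinant in $\RR^{\supp\tau}$, with $\det\emptyset=1$. For any face $E$ put
\[
\ell(E)=\sum_{\tau\supset E\text{ full}}(-1)^{n-|\tau|},\qquad
\nu_E=\sum_{\tau\supset E\text{ full}}(-1)^{n-|\tau|}\det\tau .
\]
We often omit braces around a single vertex. A vertex $D$ is \emph{thin} if $\nu_D=0$.

Let $V_E$ be the orbit closure corresponding to $E$ in the toric variety of $T$. It is a simplicial toric variety of dimension $n-|E|$, and it is compact exactly when $E$ is interior. Let $H_v$ be the divisor $V_v$ divided by the lattice length of $v$. Then $\sum_vv_jH_v$ is principal for each $j$. Hence, if $v$ is the only vertex of a face $F$ with $v_j>0$, then
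\begin{equation}\label{normal}
-v_jH_v\equiv\sum_{g}g_jH_g\quad\text{on }V_F,
\end{equation}
where $g$ runs over the vertices of the link of $F$.

\begin{lemma}\label{positive}
For every face $E$ the following hold.

1. We have $\ell(E)\ge0$. If $\ell(E)=0$, then any two compact subvarieties of complementary dimensions in $V_E$ have intersection number zero.

2. We have $\nu_E\ge0$. If $D\in E$ is thin and there is a lattice point $\sum_{v\in E}\kappa_vv$ with $0<\kappa_v<1$ for $v\ne D$, then $\ell(E)=0$. In particular, $\ell(D)=0$ for a thin vertex $D$.
\end{lemma}

\begin{proof}
1. There is a toric fibration $\pi:V_E\to\CC^{[n]\setminus\supp E}$. By the toric decomposition theorem \cite[Thms.\ D and E]{dCMM}, $R\pi_*\QQ$ is a direct sum of shifted constant sheaves on coordinate subspaces, and the number of summands supported at the origin is $\ell(E)$. On an affine space of positive dimension, the map $H_c^*\to H^*$ is zero. Thus $\ell(E)=0$ implies that $H^*_c(V_E,\QQ)\to H^*(V_E,\QQ)$ is zero. The intersection pairing of compact cycles factors through this map.

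2. Let $i(E)$ be the index in $\ZZ^n\cap\spn E$ of the lattice generated by $E$. For $F\supset E$, let $b(F,E)$ be the number of points of $\ZZ^n/(\ZZ^n\cap\spn E)$ of the form $\sum_{v\in F\setminus E}\kappa_vv$ with $0<\kappa_v<1$. Counting lattice points in a half-open parallelepiped gives $\det\tau=i(E)\sum_{E\subset F\subset\tau}b(F,E)$. Therefore
\[
\nu_E=i(E)\sum_{F\supset E}b(F,E)\,\ell(F),
\]
and the assertions follow from item 1.
\end{proof}

\subsection*{Flips}
Let $\cA$ be a finite family of non-zero vectors in $\NN^n$, with repetitions allowed, containing a vector on each axis. Given positive \emph{heights} $h=(h_v)_{v\in\cA}$, put $a_v=1/h_v$, and let $\Gamma(h)$ be generated by the points $a_vv$.

A triangulation $T$ with vertices in $\cA$ is \emph{compatible} with $h$ if for each facet there is a linear form $\omega$ with $\omega(v)\ge h_v$ on $\cA$ and with equality on the facet. In that case $\nu(\Gamma(h))=N^T_\emptyset(h)$, where
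\begin{equation}\label{expand}
\begin{split}
N^T_E(h)&:=\sum_{\tau\supset E\text{ full}}(-1)^{n-|\tau|}\det\tau\prod_{v\in\tau}a_v\\
&\phantom{:}=\prod_{v\in E}a_v\sum_{F\supset E}\nu_F\prod_{v\in F\setminus E}(a_v-1).
\end{split}
\end{equation}
By Lemma~\ref{positive}, in the region $h\le1$ the polynomial $N_E^T$ is non-negative and non-decreasing in each $a_v$. In particular, among polyhedra of the form $\Gamma(h)$ with $h\le1$, enlarging the polyhedron cannot increase the Newton number.

We recall the structure of the secondary fan (\cite[Ch.\ 7]{GKZ}, \cite[Chs.\ 4, 5]{DRS}). The heights compatible with a given triangulation form a closed polyhedral cone, and the full-dimensional cones cover the space of heights. Two triangulations $T,T'$ whose cones share a wall differ by a \emph{flip}. This means that there is a minimal linearly dependent set, or \emph{circuit}, $C=C_+\sqcup C_-$, with
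\begin{equation}\label{circuit}
\sum_{v\in C_+}\kappa_vv=\sum_{v\in C_-}\kappa_vv,\qquad\kappa_v>0,
\end{equation}
and a simplicial complex $\mathcal K$ with vertices outside $C$, such that:
\begin{itemize}
\item the faces of $T$ containing $C_-$ are the sets $(C\setminus Y)\cup L$ with $\emptyset\ne Y\subset C_+$ and $L\in\mathcal K$;
\item $T'$ is obtained by replacing these faces by the sets $(C\setminus Y)\cup L$ with $\emptyset\ne Y\subset C_-$ and $L\in\mathcal K$.
\end{itemize}
The form $\lambda_C(h)=\sum_{C_+}\kappa_vh_v-\sum_{C_-}\kappa_vh_v$ is non-positive on the cone of $T$ and non-negative on that of $T'$.

By \eqref{circuit}, $\supp C_+=\supp C_-$. Hence the full faces removed or added have the form $(C\setminus v)\cup L$, and fullness depends only on $L$. For fixed $L$, their determinants are proportional to $\kappa_v$ by Cramer's rule. For any $y\in C_+$ we obtain
\begin{equation}\label{flipN}
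N^T_\emptyset-N^{T'}_\emptyset=\lambda_CR_C,\qquad R_C=\frac{a_y}{\kappa_y}N^T_{C\setminus y}.
\end{equation}
If $|C_+|\ge2$ and $D\in C_+$, counting the same faces gives
\begin{equation}\label{flipl}
\ell^T(D)-\ell^{T'}(D)=(|C_+|-1-|C_-|)\,\ell^T(C\setminus y).
\end{equation}

\begin{lemma}\label{concave}
In the region $h\le1$, the number $\nu(\Gamma(h))$ is concave in each $a_v$ separately.
\end{lemma}

\begin{proof}
It is continuous and piecewise affine in $a_v$. Near a general point of a wall it equals $\min(N^T_\emptyset,N^{T'}_\emptyset)$, by \eqref{flipN} and $R_C\ge0$. This proves concavity on general lines parallel to the $a_v$-axis, and continuity gives it on all of them.
\end{proof}

\subsection*{The exponent}
For $r>1$, let $\Gamma[r]$ be generated by $\Gamma$ and $re_1,\dots,re_n$. For a convenient lattice polyhedron $\Gamma$ with $\nu(\Gamma)>0$ put
\[
\theta(\Gamma)=\inf\{r>1:\nu(\Gamma[r])=\nu(\Gamma)\}.
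\]
By monotonicity and continuity, $\nu(\Gamma[r])=\nu(\Gamma)$ holds exactly when $r\ge\theta(\Gamma)$.

\begin{theorem}[cf.\ \cite{Sig}]\label{formula}
If $f$ is a convenient non-degenerate isolated singularity, then $\LL(f)=\theta(\Gamma_+(f))-1$. In particular, $\theta\ge2$.
\end{theorem}

\begin{proof}
Write $\Gamma=\Gamma_+(f)$ and $\mu=\mu(f)$. Fix integers $N>k\ge1$ and put $r=N/(N-k)$. Consider
\[
F(z,y)=f(z)+y^kl(z)+cy^N,
\]
with a general linear form $l$ and a general constant $c$. We show that each of the inequalities $r\ge\LL(f)+1$ and $r\ge\theta(\Gamma)$ is equivalent to $\mu(F)=(N-1)\mu$. Since $r$ is an arbitrary rational number greater than $1$, this suffices.

Choose linear coordinates with $l=z_1$. Let $m_q$ and $b_q$ be the orders of $z_1$ and $\partial f/\partial z_1$ on the branches of the polar curve $\{\partial f/\partial z_j=0,\ j\ge2\}$, counted with multiplicities. By \cite[\S1]{Tei}, $\mu=\sum b_q$ and $\LL(f)=\max b_q/m_q$. The two remaining derivatives of $F$ are $\partial f/\partial z_1+y^k$ and $y^{k-1}(kz_1+cNy^{N-k})$. Intersecting them on the product of each branch with the $y$-line gives
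\[
\mu(F)=\sum_q\bigl((k-1)b_q+\min\{(N-k)b_q,\,km_q\}\bigr).
\]
This equals $(N-1)\mu$ if and only if $\LL(f)\le k/(N-k)=r-1$.

In the original coordinates $F$ is convenient, and it is non-degenerate by Bertini's theorem. For real $M\in[k,N]$, let $\varphi(M)$ be the Newton number of the polyhedron generated by $\Gamma\times\{0\}$, the points $(e_j,k)$ and $Me_{n+1}$. Then $\varphi(k)=(k-1)\mu$ and $\varphi(N)=\mu(F)$.

Give $e_{n+1}$ the height $1/M$, and give the vertices of $\Gamma$ and the points $(e_j,k)$ the height $1$. Divide $[k,N]$ into intervals on each of which a single triangulation is compatible with these heights. On such an interval, the link of $e_{n+1}$ projects to a triangulation $T$ of $\RR^n_+$, and the slope of $\varphi$ is $\nu_\emptyset(T)$. Moreover, $T$ is compatible with the heights $1$ on the vertices of $\Gamma$ and $1-k/M$ on the $e_j$. With $\rho=M/(M-k)$, formula \eqref{expand} gives
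\[
\mu\ge\nu(\Gamma[\rho])=\sum_{E\subset\{e_1,\dots,e_n\}}\nu_E(T)(\rho-1)^{|E|}\ge\nu_\emptyset(T).
\]
So the slope is at most $\mu$, and it equals $\mu$ if and only if $\nu(\Gamma[\rho])=\mu$ throughout the interval. Hence $\varphi(N)=(N-1)\mu$ if and only if $\nu(\Gamma[\rho])=\mu$ for all $\rho\ge r$.
\end{proof}

\section{Thin vertices}

We show here that faces containing a thin vertex must be pyramids in a strong sense. The first lemma is a lattice version of P.~Seymour's linear algebra argument for colouring hypergraphs \cite{Sey}.

\begin{lemma}\label{split}
Let $M$ be a non-singular square matrix with entries in $\NN$. There is a row vector $\kappa$ with entries in $[0,1]$ such that $\kappa M$ is integral and every column with sum at least $2$ is \emph{split}. This means that it has a non-zero entry in a row $v$ with $\kappa_v>0$, and in a row $v'$, possibly the same, with $\kappa_{v'}<1$.
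\end{lemma}

\begin{proof}
Permute rows and columns so that $M$ is block upper triangular with as many square diagonal blocks as possible. If $R$ is a non-empty proper set of rows of a diagonal block $Q$, then fewer than $|R|$ columns of $Q$ are supported in $R$. We define $\kappa$ block by block.

Let $c$ be the contribution of the earlier rows to the entries of $\kappa M$ in the columns of $Q$. If $c$ is not integral, let $-t$ be its fractional part. Otherwise let $t=(1,0,\dots,0)$. Put $\xi=tQ^{-1}\neq0$. On the support of $\xi$ choose $\kappa_v\equiv\xi_v$ modulo $1$, in $(0,1]$ if $\xi_v>0$ and in $[0,1)$ if $\xi_v<0$.

As long as the set $R$ of unassigned rows of $Q$ is non-empty, choose a non-zero vector $\xi'$ supported in $R$ and orthogonal to the columns of $Q$ supported in $R$. Put $\kappa_v=1$ where $\xi'_v>0$ and $\kappa_v=0$ where $\xi'_v<0$. At the end, $\kappa Q+c\equiv t+c$ is integral.

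A column $j$ with $t_j=0$ is orthogonal to the first of the chosen vectors whose support it meets. It therefore meets entries of both signs, and is split. A column with $c_j\notin\ZZ$ is split by an earlier row.

It remains to treat the first column when $t=(1,0,\dots,0)$. Suppose that its sum in $M$ is at least $2$ and that it is not split. It meets a row with $\xi_v>0$, so $\kappa_v=1$ on all rows that it meets. On those in the support of $\xi$, the number $\xi_v$ is then a positive integer. Since $t_1=1$, there is only one such row, and the entry there is $1$. Hence the column also meets a row outside the support of $\xi$. Repeating the construction with $-t$ and the same vectors $\xi'$ splits it.
\end{proof}

We call a pair of faces $\rho\subset F$ a \emph{test pair} if either
\begin{itemize}
\item[(i)] $\rho=F$ is a facet, or
\item[(ii)] $\rho$ is full, $|\rho|=n-2$, and $F=\rho\cup g$ is interior, where $g$ is a vertex.
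\end{itemize}
We write $|F|_j=\sum_{v\in F}v_j$.

\begin{proposition}\label{pyramid}
If $\rho\subset F$ is a test pair and $D\in\rho$ is thin, then $|F|_j=1$ for some $j\in\supp\rho\setminus\supp D$.
\end{proposition}

\begin{proof}
Suppose not. Then each $j\in\supp\rho$ belongs to $\supp D$ or to $\supp(F\setminus\rho)$, or satisfies $|\rho|_j\ge2$. Apply Lemma~\ref{split} to the matrix whose rows are the vertices of $\rho$, viewed in $\RR^{\supp\rho}$. Put
\begin{align*}
E&=\{D\}\cup\{v\in\rho:0<\kappa_v<1\},\\
F_i&=E\cup\{v\in\rho:\kappa_v=i\}\cup(F\setminus\rho)\qquad(i=0,1).
\end{align*}
Then $\ell(E)=0$ by Lemma~\ref{positive}. Both $F_0$ and $F_1$ are interior, so $V_{F_0}$ and $V_{F_1}$ are compact. They have complementary dimensions in $V_E$.

In case (i) they meet in a single point, and their intersection number is positive. In case (ii) it is a positive multiple of $H_g\cdot V_F$. Take a facet $F\cup g'$. By linear independence, $g'_j>0$ for some $j\notin\supp\rho$, and \eqref{normal} gives $H_g\cdot V_F<0$. Both conclusions contradict Lemma~\ref{positive}.
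\end{proof}

In small codimension there is a statement in the opposite direction.

\begin{proposition}\label{witness}
Let $\sigma$ be a face with $|\sigma|\ge n-3$ and $\nu_\sigma\ne0$. There is a test pair $\rho\subset F$ with $\sigma\subset\rho$ and $|F|_j\ge2$ for all $j\in\supp\rho\setminus\supp\sigma$.
\end{proposition}

\begin{proof}
Suppose not, and put $J=[n]\setminus\supp\sigma$, so that $|J|\le3$. Every facet $\tau\supset\sigma$ then has $|\tau|_j=1$ for some $j\in J$.

Call $v\in\tau$ an apex if, for some $j(v)\in J$, it is the only vertex of $\tau$ with non-zero $j(v)$-th coordinate. The full faces that contain $\sigma$, lie in $\tau$ and lie in no other facet are obtained from $\tau$ by deleting any set of apices. Together they contribute $\det\tau\prod(1-1/v_{j(v)})=0$ to $\nu_\sigma$, the product being over the apices. Thus $\nu_\sigma$ is the sum over the \emph{shared} full faces $\rho\supset\sigma$, that is, those lying in several facets. Such a face has at most $n-2$ elements.

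If a shared face $\rho$ has $n-2$ elements, its link is a path with an inner vertex $g$, and $\rho\subset\rho\cup g$ is a test pair. So
\begin{equation}\label{corner}
|\rho\cup g|_j=1\quad\text{for some }j\in J\cap\supp\rho,
\end{equation}
which forces $|J|=3$. A shared face with $n-3$ elements also forces $|J|=3$. Since shared faces exist, $\sigma$ is full and its link is a non-trivial triangulation of a triangle. The shared faces are $\sigma$ and the faces $\sigma\cup b$, where $b$ is a corner lying in several small triangles.

For such a corner, \eqref{corner} says that $b_j=1$ and that $b$ is joined by an edge to an inner point of the opposite side. Two such edges from different corners would cross, so there is at most one such corner.

There is also at least one. Indeed, every small triangle has an edge on the boundary, and hence at most two neighbours. As the adjacency graph is connected, at most two small triangles have only one neighbour. If each corner lay in a single small triangle, there would be three.

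It follows that $\nu_\sigma=\det(\sigma\cup b)-\det\sigma=0$, a contradiction.
\end{proof}

\section{The main result}

By a \emph{deformation} of an isolated singularity $f_0$ we mean a holomorphic family $(f_t)$ of germs at $0\in\CC^n$ with $f_t(0)=0$. It is \emph{non-degenerate} if $f_t$ is non-degenerate for all small $t$, including $t=0$.

\begin{theorem}\label{main}
1. If $n\le5$, then $\LL(f_t)=\LL(f_0)$ for small $t$ in every non-degenerate $\mu$-constant deformation of an isolated singularity in $\CC^n$.

2. If $n\ge6$, then for each integer $k\ge7$ there is such a deformation with $\LL(f_0)=\frac43k-1$ and $\LL(f_t)=2k-5$ for small $t\ne0$.
\end{theorem}

We need four auxiliary facts. The first holds in every dimension and turns a jump of the exponent into a flip. For a linear form $\omega$ we write $\omega_j=\omega(e_j)$.

\begin{proposition}\label{jump}
Let $\Gamma_0$ be a convenient lattice polyhedron, and let $\Gamma_1$ be generated by $\Gamma_0$ and a point $A\in\NN^n$. Suppose that $\nu(\Gamma_0)=\nu(\Gamma_1)>0$ and $\theta(\Gamma_0)<\theta(\Gamma_1)$. Then there are a triangulation $T$, a flip of $T$ on a circuit $C$, a linear form $\omega$, an index $x$ and a number $0<s<1/2$ such that:

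1. $A$ and $B=2e_x$ are distinct elements of $C_+$, both thin in $T$, and $\nu_{C\setminus y}\ne0$ for $y\in C_+$;

2. $\omega(A)=1$, and each $v\in C$ has $\omega(v)\le1$, with equality if $v$ is not of the form $2e_j$;

3. $\omega_j\ge s$ for all $j$, $\omega_j>s$ for $j\in\supp A$, and $\omega_x=s$ if $x\notin\supp A$.
\end{proposition}

\begin{proof}
Write $\mu=\nu(\Gamma_0)$ and $\theta_i=\theta(\Gamma_i)$. Let $\cA$ consist of the vertices of $\Gamma_0$, the point $A$ and the points $B_j=2e_j$. Let $\Lambda$ be the set of heights $h\le1$ equal to $1$ on the vertices of $\Gamma_0$. On $\Lambda$, the function $\Phi(h)=\mu-\nu(\Gamma(h))$ is non-negative and non-decreasing in each height.

Choose $\varepsilon>0$ with $(1+\varepsilon)/\theta_1<1/\theta_0$. Define $h(s)\in\Lambda$ by
\[
h_A=1,\qquad h_{B_j}=
\begin{cases}2(1+\varepsilon)s,&j\in\supp A,\\ 2s,&j\notin\supp A.\end{cases}
\]
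Then $\Phi(h(s))$ vanishes for small $s$ and is positive for $s>1/\theta_1$. From now on, let $s$ be its largest zero and put $h^*=h(s)$. We have $s\le1/\theta_1<1/2$.

Take a convex neighbourhood $U$ of $h^*$ on which $h_{B_j}<2/\theta_0$, so small that every triangulation compatible with a point of $U$ is compatible with $h^*$. If we start in $U\cap\Lambda$ and make $a_A$ large, then $\Gamma(h)\subset\Gamma_0[\theta_0]$, and $\Phi$ vanishes. By Lemma~\ref{concave}, $\Phi$ is convex in $a_A$. Therefore
\begin{equation}\label{strict}
\Phi\text{ is strictly decreasing in }a_A\text{ wherever }\Phi>0\text{ in }U\cap\Lambda.
\end{equation}

Choose $p_0,p_1\in U\cap\Lambda$ with the same $A$-height, slightly below $1$, as follows. All $B_j$-heights of $p_0$ are below those of $h^*$, all those of $p_1$ are above, and $\Phi(p_1)>0$. Then $\Phi=0$ near $p_0$. The forms $\lambda_C$ that are non-constant on $\Lambda$ define a finite hyperplane arrangement there. For a general choice, the segment $[p_0,p_1]$ crosses its hyperplanes transversally and one at a time. Let $p$ be the last zero of $\Phi$ on the segment.

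Take a short piece $[p_-,p_+]$ of the segment around $p$. Translate it by a very small general vector in the space of all heights. It then passes through the cones of triangulations $T_0,\dots,T_m$, related by flips on circuits $C_1,\dots,C_m$. All the $T_i$ are compatible with $p$ and with $h^*$. Since $p_\pm$ lie on none of the hyperplanes, $T_0$ and $T_m$ are compatible with all points of $\Lambda$ near $p_-$ and $p_+$, respectively.

The function $\Phi$ vanishes at all points of $\Lambda$ below $p_-$. Hence the polynomial $N^{T_0}_\emptyset$ equals $\mu$ on all of $\Lambda$. By \eqref{flipN},
\[
\Phi=\sum_{i=1}^m\lambda_{C_i}R_{C_i}\quad\text{near }p_+\text{ in }\Lambda .
\]
Each $\lambda_{C_i}$ vanishes at $p$ and increases strictly along the segment. So on $\Lambda$ these forms are positive multiples of one another, they are positive at $p_+$, and some $h_{B_x}$ has a positive coefficient in them. The $R_{C_i}$ are non-negative and non-decreasing in $a_A$. By \eqref{strict}, the coefficient of $h_A$ must therefore be positive too. Thus $A,B_x\in(C_i)_+$ for all $i$.

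Let $i$ be the first index for which $R_{C_i}$ is not identically zero on $\Lambda$. Put $T=T_{i-1}$ and $C=C_i$. Then $N^T_\emptyset$ is constant on $\Lambda$. Since $T$ is compatible with $h^*$ and $\lambda_C(h^*)=0$, there is a form $\omega$ with $\omega(v)\ge h_v^*$ on $\cA$ and with equality on $C$. This gives items 2 and 3.

Finally, on $\Lambda$ the function $R_C$ is the product of $\prod_{v\in C}a_v$ and a non-zero polynomial in those $a_{B_j}$ with $B_j\notin C$. Replace these vertices of $T$ by positive integer multiples at which the polynomial does not vanish. Then $\nu_{C\setminus y}\ne0$. As $N^T_\emptyset$ is independent of $a_A$ and of all the $a_{B_j}$, formula \eqref{expand} shows that $A$ and $B_x$ are thin.
\end{proof}

The second fact is the only place where the dimension is restricted.

\begin{proposition}\label{noflip}
For $n\le5$, conditions 1--3 of Proposition~\ref{jump} cannot all hold.
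\end{proposition}

\begin{proof}
Suppose that they hold, and put $S=\supp C$. We have $3\le|C|\le n+1\le6$, so Proposition~\ref{witness} applies to $C\setminus y$. It gives $L\in\mathcal K$ such that $F=(C\setminus y)\cup L$ belongs to a test pair $\rho\subset F$, with $C\setminus y\subset\rho$ and $|F|_j\ge2$ on $\supp\rho\setminus S$. The same $L$ works for every $y\in C_+$, and the type (i) or (ii) does not depend on $y$.

Call $j\in S$ a \emph{unit coordinate} if $|C_-\cup L|_j=1$. Its \emph{owner} is the vertex $v\in C_-$ with $v_j=1$. By condition 2, every owner has $\omega(v)=1$.

\smallskip
\emph{Step 1. Unit coordinates.} We claim the following.
\begin{itemize}
\item[(a)] For each $y\in C_+$ there is a unit coordinate at which $y$ is positive and all other elements of $C_+$ vanish.
\item[(b)] Assume type (i). Let $y,y'\in C_+$ be distinct, with $\{y,y'\}\ne\{A,B\}$. Among the unit coordinates at which all elements of $C_+\setminus\{y,y'\}$ vanish, there are two with different owners.
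\end{itemize}
For (a), note that $C\setminus y$ contains $A$ or $B$. Proposition~\ref{pyramid} gives $j\in S$ with $|(C\setminus y)\cup L|_j=1$. Since $\supp C_-=\supp C_+=S$, this coordinate is as required.

For (b), we may assume that the two coordinates given by (a) for $y$ and $y'$ have the same owner $p$. The face $F=(C\setminus\{y,y'\})\cup L$ is interior and has $n-1$ elements. The face $F\setminus p$ vanishes at both coordinates, so it is full. Proposition~\ref{pyramid}, applied to $F\setminus p\subset F$, gives $j\in\supp(F\setminus p)$ with $|F|_j=1$. By the choice of $L$ we have $j\in S$. So $j$ is a unit coordinate of the required kind whose owner is not $p$.

By (a) for $B$, the coordinate $x$ is a unit coordinate, and $A_x=0$. Thus $\omega_x=s$. Let $q$ be the owner of $x$. Normalize \eqref{circuit} by $\kappa_A=1$, and write $\kappa_BB=ce_x$. Then $\kappa_q=c$.

\smallskip
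\emph{Step 2. The size of the circuit.} Suppose first that $C_+=\{A,B\}$. Applying $\omega$ to \eqref{circuit} gives $1+cs=\sum_{C_-}\kappa_v\omega(v)$. By (a), there is a unit coordinate $z\ne x$ with $A_z\ge1$. Its owner has coefficient $A_z$. This owner must be $q$, since otherwise $A_z+c\le1+cs$. Then $c=A_z$ is an integer with $c(1-s)\le1$, so $c=1$.

Now $A+e_x-q=\sum_{C_-\setminus q}\kappa_vv$ is a non-negative integer vector of weight $s$, supported in $\supp A$. This contradicts condition 3. Hence $|C_+|\ge3$.

In type (ii) we would have $3\le|C\setminus y|\le|\rho|=n-2$. Then $|C_+|=3$, $|C_-|=1$ and $\rho=C\setminus y$. The link of $\rho$ is a path with $m\ge2$ edges, so $\ell(\rho)=m-1>0$. By \eqref{flipl}, $\ell(A)>0$, contrary to Lemma~\ref{positive}.

So we are in type (i), and (b) gives $|C_-|\ge2$. If $|C_+|\ge4$, then $|C_+|=4$, $|C_-|=2$, and $C\setminus y$ is a facet. Again \eqref{flipl} gives $\ell(A)>0$. We conclude that
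\[
C_+=\{A,B,y\},\qquad|C_-|\le3.
\]

Put $\kappa=\kappa_y$. The owner of a unit coordinate $j\ne x$ has coefficient $A_j+\kappa y_j$ in \eqref{circuit}. Applying $\omega$ gives
\begin{equation}\label{owners}
\sum_{v\text{ an owner}}\kappa_v\le1+\kappa+cs.
\end{equation}
By (b) for $\{B,y\}$, there is a unit coordinate $u$ with $A_u=0$ and with an owner $p\ne q$. Thus $\kappa_p=k\kappa$, where $k=y_u\ge1$. By (a), there is a unit coordinate $z$ with $A_z\ge1$ and $y_z=0$. By \eqref{owners}, every such $z$ is owned by $p$ or by $q$.

\smallskip
\emph{Step 3. Some such $z$ is owned by $q$.} Suppose not. Then $A_z=\kappa_p=k\kappa\ge\max(1,\kappa)$. By (b) for $\{A,y\}$, there is a unit coordinate $i\ne x$ whose owner is not $p$. That owner has coefficient at least $\min(1,\kappa)$, so it is $q$ by \eqref{owners}. Hence $c=A_i+\kappa y_i$, and $y_i\ge1$ by our supposition. Inequality \eqref{owners} gives
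\[
c/2<c(1-s)\le1+\kappa-A_z\le\min(1,\kappa).
\]
It follows that $y_i=1$, $A_i=0$ and $c=\kappa$. Then $A_z\le1+\kappa s<1+A_z/2$, so $A_z=1$. Also $\omega(y)=1$, since $y$ has two non-zero coordinates.

The indices $x,z,u,i$ are distinct, and the integer vectors
\[
A+e_u-p\qquad\text{and}\qquad y+e_x-q-ke_u
\]
vanish at all four. Their weights are $\omega_u>0$ and $s-k\omega_u$. So there is a fifth index $j$, both vectors are multiples of $e_j$, and $A_j>0$. Consequently $s$ is an integer multiple of $\omega_j$. This is impossible, because $\omega_j>s$.

\smallskip
\emph{Step 4. The remaining circuit.} Let $z$ be owned by $q$. Then $c=A_z$, and \eqref{owners} gives $c(1-s)\le1$, so $c=1$. The relation \eqref{circuit} becomes
\[
\alpha:=A+e_x-q=\kappa(kp-y)+\kappa_GG,
\]
where $G$ is the third element of $C_-$. If there is none, the last term is omitted.

The integer vector $\alpha$ vanishes at $x,z,u$ and has weight $s$. Its positive coordinates lie in $\supp A$. By condition 3, it must also have a negative coordinate. Thus $n=5$, and we may call the two remaining indices $1$ and $2$, with $\alpha_1<0<\alpha_2$.

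Since $-\alpha_1\le\kappa y_1$, we have $y_1>0$, and hence $\omega(y)=1$. Therefore
\[
\kappa(k-1)\le\omega(\alpha)=s\le\omega_1\le\kappa y_1\omega_1<\kappa.
\]
So $k=1$. The vector $\beta=y-p$ vanishes at $x,z,u$ and has weight zero. It follows that $G$ exists and that
\[
\alpha+\kappa\beta=\kappa_GG.
\]
This gives $\beta_1>0$, and then $\beta_2<0$. In particular, $q_1>0$ and $p_2>0$.

\smallskip
\emph{Step 5. A compact surface.} The face $F=\{B,q,p\}$ is interior, so $V_F$ is a compact surface in the fourfold $V_B$. Recall that $\ell(B)=0$.

The link of $F$ is a cycle in which $A,G,y$ are consecutive. It defines a complete fan in $\RR^5/\spn F$, which we identify with the plane of coordinates $1,2$. The images of $A,G,y$ are $\alpha,G,\beta$. The vector $G$ lies in the closed first quadrant, while $\alpha$ and $\beta$ lie in the open second and fourth quadrants. So no other vertex of the link maps to the closed first quadrant. In particular, $G$ is the only vertex $g$ of the link with $g_z=g_u=0$.

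Walk along the link from $y$ to $A$, avoiding $G$. We find consecutive vertices $g,g'$ with $g_z=0<g'_z$, and then $g_u>0$. By \eqref{normal}, $H_q\cdot V_{F\cup g}<0$. If $\{B,q,g\}$ were interior, the compact surfaces $V_{\{B,q,g\}}$ and $V_F$ would therefore have non-zero intersection number in $V_B$, contrary to Lemma~\ref{positive}. The support of $\{B,q,g\}$ contains $x,z,u,1$, so $q_2=0$. Walking from $A$ to $y$, with $(p,u)$ in place of $(q,z)$, shows in the same way that $p_1=0$.

Now \eqref{normal} gives, on $V_F$,
\[
-H_q\equiv\sum_gg_zH_g\equiv\sum_g\frac{g_1}{q_1}H_g,\qquad
-H_p\equiv\sum_gg_uH_g\equiv\sum_g\frac{g_2}{p_2}H_g.
\]
Write $-H_q\equiv M_1+E_1$ and $-H_p\equiv M_2+E_2$, where
\[
E_1=\sum_g\min(g_z,g_1/q_1)H_g,\qquad E_2=\sum_g\min(g_u,g_2/p_2)H_g.
\]
The linear forms $g_1-q_1g_z$ and $g_2-p_2g_u$ define two independent characters of the torus of $V_F$. Up to positive factors, $M_1$ and $M_2$ are the classes of the general level curves of these characters. The two pencils have no fixed components, and their general members meet in the torus. So $M_1$ and $M_2$ are nef, and $M_1\cdot M_2>0$.

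The effective divisors $E_1$ and $E_2$ have no common component. Indeed, if $g_z,g_u,g_1,g_2$ were all positive, a facet containing $F\cup g$ would violate Proposition~\ref{pyramid} for $D=B$. Hence
\[
H_q\cdot H_p\cdot V_F=(M_1+E_1)\cdot(M_2+E_2)>0.
\]
Thus $V_F$ has positive self-intersection in $V_B$. This contradicts Lemma~\ref{positive}.
\end{proof}

The last two facts concern the family \eqref{family}, with $k\ge7$ and $|t|\le1/2$.

\begin{proposition}\label{exponents}
The family \eqref{family} is a $\mu$-constant family of isolated singularities. Moreover, $\LL(f_0)=\frac43k-1$ and $\LL(f_t)=2k-5$ for $t\ne0$.
\end{proposition}

\begin{proof}
Give $(x,y,z,u,v,w)$ the weights $(1,2,3,2,4,2)$. Then $f_t=P_t+wx^k+y^{k-2}$, where $P_t$ is quasihomogeneous of degree $8$. The critical points of $P_t$ are given by
\begin{gather*}
vz=0,\qquad 2uz+vx=0,\qquad xz-ty^2+2v=0,\qquad z^2-y^3+4u^3=0,\\
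y(2w^2-3uy-2tv)=0,\qquad w(y^2+2w^2)=0.
\end{gather*}
If $z\ne0$, we get the points $(t\zeta,\zeta^2,\zeta^3,0,0,0)$. If $z=y=0$, we get the $x$-axis. If $z=0\ne y$, then $y^3=4u^3$ and $3u/y\in\{-t^2,-1-t^2\}$. This is impossible, since $3\cdot4^{-1/3}>5/4$.

Consider an arc $(t(\tau),\gamma(\tau))$ with $\gamma(0)=0$, $\gamma\ne0$ and $t(0)=t_0$, where $|t_0|\le1/2$. After a ramified change of parameter, write
\[
\gamma=(\lambda X,\lambda^2Y,\lambda^3Z,\lambda^2U,\lambda^4V,\lambda^2W),
\]
where $\lambda(0)=0$ and $(X,\dots,W)$ is holomorphic with a value $\xi\ne0$ at $\tau=0$. Normalize orders by $\ord\lambda=1$. Put
\[
\varepsilon=\lambda^{k-6},\qquad F=P_t(X,\dots,W)+\varepsilon WX^k+\varepsilon^2Y^{k-2}.
\]
Then $\ord\gamma\ge1$ and $\ord\nabla f_t\le7+\ord\nabla F$, where $\nabla F$ is the gradient in $X,\dots,W$. After multiplying $\lambda$ by a constant, there are three cases.

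\smallskip
a) \emph{The point $\xi$ is not critical for $P_{t_0}$.} Then $\ord\nabla f_t\le7$.

\smallskip
b) \emph{$\xi=(1,0,0,0,0,0)$.} Suppose that $\nabla F=o(|\varepsilon|^{4/3})$. The components $F_V$ and $F_Z$ give
\[
Z=O(Y^2)+o(|\varepsilon|^{4/3}),\qquad V=O(UY^2)+o(|\varepsilon|^{4/3}).
\]
Put $\delta=|(Y,U,W)|$ and $Q=U^4-UY^3+W^2Y^2+W^4$. The components $F_Y,F_U,F_W$ then give
\[
\nabla Q+(0,0,\varepsilon)=O(\delta^4)+o(\varepsilon).
\]
The quartic $Q$ has an isolated critical point, by the computation above with $t=z=0$. Hence $\delta^3\asymp|\varepsilon|$. From $2W(Y^2+2W^2)\sim-\varepsilon$ we get $|W|\asymp|\varepsilon|^{1/3}$. Since $VZ=O(|\varepsilon|^{5/3})$, the derivative $F_X=VZ+k\varepsilon WX^{k-1}$ has exact size $|\varepsilon|^{4/3}$. This is a contradiction. So
\[
\ord\nabla f_t\le7+\tfrac43(k-6)=\tfrac43k-1.
\]

c) \emph{$\xi=(t_0,1,1,0,0,0)$.} Suppose that $\nabla F=o(\varepsilon^2)$. The components $F_W,F_X,F_Z$ give, in turn,
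\[
W=-\tfrac12t_0^k\varepsilon+o(\varepsilon),\quad
V=\tfrac k2t_0^{2k-1}\varepsilon^2+o(\varepsilon^2),\quad
U=-\tfrac k4t_0^{2k}\varepsilon^2+o(\varepsilon^2).
\]
Substitution in $F_Y=-3UY^2-2tVY+2W^2Y+(k-2)\varepsilon^2Y^{k-3}$ yields
\begin{equation}\label{FY}
F_Y=(k-2)\bigl(1-\tfrac14t_0^{2k}\bigr)\varepsilon^2+o(\varepsilon^2),
\end{equation}
a contradiction. So $\ord\nabla f_t\le7+2(k-6)=2k-5$.

\smallskip
In no case does $\nabla f_t$ vanish identically along the arc. By the curve selection lemma, the set $\{\nabla f_t=0\}$ coincides with the $t$-axis near each point $(t_0,0)$. Hence the singularities are isolated and, by conservation of multiplicity, $\mu(f_t)$ is constant. Also $\LL(f_t)\le2k-5$ by \eqref{arcs}.

Now let $t\equiv0$, and return to case c). Put $a=\ord X\in(0,\infty]$, so that $\ord\gamma=1+\min(a,1)$. If $a>1$, the quotient in \eqref{arcs} is at most $(2k-5)/2$. If $a\le1$, note that
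\[
ZF_V-2F_X=XZ^2-2k\varepsilon WX^{k-1}
\]
has order $a$. The quotient is then at most $(7+a)/(1+a)\le7$. Together with a) and b), this gives $\LL(f_0)\le\frac43k-1$. Equality is attained on the curve $y=z=u=v=0$, $4w^3=-x^k$.

Finally, fix $t\ne0$ and put $X=t$. At $(t,1,1,0,0,0)$, the Hessian determinant of $P_t$ in $(Y,Z,U,V,W)$ is $2t^2\ne0$. By the implicit function theorem, the equations $F_Y=F_Z=F_U=F_V=F_W=0$ have a solution through this point that is holomorphic in $\varepsilon$. On it $W=O(\varepsilon)$, and
\[
3Y^2U+2tYV=O(\varepsilon^2),\qquad2ZU+tV=0.
\]
The determinant of this system tends to $-t$. So $U,V=O(\varepsilon^2)$, and hence $F_X=O(\varepsilon^2)$. The corresponding arc has $\ord\gamma=1$ and $\ord\nabla f_t\ge2k-5$.
\end{proof}

\begin{proposition}\label{nondeg}
Every member of the family \eqref{family} is non-degenerate.
\end{proposition}

\begin{proof}
Let $\omega$ be a positive weight whose minimum on the monomials of $f_t$ is $1$. Let $g$ be the sum of the terms of weight $1$, and suppose that $g$ has a critical point in $(\CC^*)^6$. No variable can occur in exactly one term of $g$. Looking at $x$ and $z$, we see that $g$ contains all or none of $uz^2$, $vxz$, $wx^k$.

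Suppose that it contains all three. From $\omega_w,\omega_u\ge1/4$ we get $\omega_x\le3/(4k)<1/8$ and $\omega_z\le3/8$. Hence $\omega_v>1/2$, and $v^2$ is absent. So $vy^2$ is present, which means that $t\ne0$ and $\omega_x+\omega_z=2\omega_y$. Together with $3\omega_y\ge2\omega_z$, this gives $\omega_z\le3\omega_x<3/8$. Thus $u^4$ is absent, $uy^3$ is present, and $(\omega_y,\omega_z)=(2\omega_x,3\omega_x)$.

The weights of $y^{k-2}$ and $w^2y^2$ are now $(2k-4)\omega_x$ and $2-(2k-4)\omega_x$, so both equal $1$. Then $\omega_w=(k-4)/(2k-4)>1/4$. Therefore
\[
g=u(z^2-y^3)+v(xz-ty^2)+w^2y^2+wx^k+y^{k-2}.
\]
By $g_u=g_v=0$ and quasihomogeneity, we may assume $(x,y,z)=(t,1,1)$. The computation leading to \eqref{FY}, now exact, gives $g_y=(k-2)(1-t^{2k}/4)\ne0$. This is a contradiction.

Suppose that $g$ contains none of the three. Then it contains at least one of the binomials
\[
u^4-uy^3,\qquad w^4+w^2y^2,\qquad v^2-tvy^2\quad(t\ne0).
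\]
So $\omega_y=1/4$, the term $y^{k-2}$ is absent, and $g$ is a sum of some of these binomials. At the critical point, those that occur have absolute values
\[
3\cdot4^{-4/3}|y|^4,\qquad\tfrac14|y|^4,\qquad\tfrac14|t|^2|y|^4,
\]
respectively. Each of these numbers exceeds the sum of those following it. Hence $g\ne0$ at the critical point, contrary to Euler's identity.
\end{proof}

\begin{proof}[Proof of the main theorem]
1. Fix a small $t$. The coefficients of $f_0$ at the vertices of $\Gamma_+(f_0)$ remain non-zero in $f_t$, so $\Gamma_+(f_0)\subset\Gamma_+(f_t)$. Add $\sum c_jz_j^K$ to both germs, with $K>\mu(f_0)+1$ and general $c_j$. By finite determinacy, this changes neither $\mu$ nor $\LL$. Non-degeneracy is preserved: a face containing no $Ke_j$ is a face of the old polyhedron, and Bertini's theorem applies to the other faces. We may thus assume that both germs are convenient.

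Pass from $\Gamma_+(f_0)$ to $\Gamma_+(f_t)$ by adding one vertex at a time. By Kushnirenko's theorem and monotonicity, all the polyhedra obtained have the same Newton number. If $\Gamma_0\subset\Gamma_1$ are two consecutive ones, then $\nu(\Gamma_1[r])\le\nu(\Gamma_0[r])$, and so $\theta(\Gamma_0)\le\theta(\Gamma_1)$. Propositions~\ref{jump} and~\ref{noflip} exclude strict inequality. Theorem~\ref{formula} now gives $\LL(f_t)=\LL(f_0)$.

2. For $n=6$, apply Propositions~\ref{exponents} and~\ref{nondeg}. For $n>6$, add the squares of $n-6$ new variables. This preserves $\mu$, $\LL$ and non-degeneracy.
\end{proof}

\section{Concluding remarks}

The main theorem also settles the topological version of the question in non-degenerate families.

\begin{corollary}
The {\L}ojasiewicz exponent is constant in all non-degenerate deformations of isolated singularities in $\CC^n$ with constant embedded topological type if and only if $n\le5$. For $n\ge6$, its jump in such a deformation can be arbitrarily large.
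\end{corollary}

\begin{proof}
The embedded topological type determines $\mu$, which gives the assertion for $n\le5$. For $n\ge6$, a $\mu$-constant family has constant embedded topological type by the theorem of L\^e and Ramanujam \cite{LR}. The jump in Theorem~\ref{main} equals $\frac23(k-6)$.
\end{proof}

The smallest member of the series \eqref{family} is $k=7$, where the exponent jumps from $25/3$ to $9$. For every $k\geq7$ the integer part of $\LL$ jumps as well.

Non-degeneracy cannot be dropped from the first part of Theorem~\ref{main}. Completing the square in $v$ turns \eqref{family} into a $\mu$-constant family in five variables with the same jump. By the theorem, that family cannot be made non-degenerate by any change of coordinates depending holomorphically on $t$, although this becomes possible after adding the square of one new variable.

\end{document}
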